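\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\No}{\mathbf{No}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\Sch}{S}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title{An O-minimal Structure with No Transexponential Expansion}
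\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an o-minimal expansion of the real field all of whose o-minimal expansions are exponentially bounded. Its Hardy field has no Hardy field extension that is closed under composition and elementarily equivalent to the differential field of surreal numbers. The obstruction is parametric resonance in a linear differential equation of order~$2$. For a natural family of structures we show that this is the only obstruction to transexponential growth.
\end{abstract}


\maketitle

\section*{Introduction}

\noindent
Aschenbrenner, van den Dries, and van der Hoeven~\cite{No} showed that the field $\No$ of surreal numbers, with the derivation from~\cite{BM}, is elementarily equivalent to the differential field $\T$ of transseries and contains a copy of every Hardy field. They later proved a converse of sorts: every Hardy field has a Hardy field extension that is elementarily equivalent to $\No$ and has no countable gaps~\cite{Max,Gaps}. Germs can also be composed, and one goal of their program~\cite{ICM} is to bring composition into this correspondence.

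The main source of Hardy fields closed under composition is o-minimality. There, Speissegger's Pfaffian closure~\cite{Sp} takes care of differential equations of order~$1$, and Chernikov, Kaplan, and Padgett~\cite{CKP} have just obtained an o-minimal structure that is not exponentially bounded. One may therefore hope that the Hardy field of any o-minimal structure can be made to resemble $\No$ by passing to an o-minimal expansion. This fails both for its rates of growth and for its elementary theory:

\begin{theoremintro}\label{thm1}
There is an o-minimal expansion $\mathcal R$ of the real exponential field such that every o-minimal expansion of $\mathcal R$ is exponentially bounded and has a Hardy field that is not elementarily equivalent to $\No$ as an ordered differential field.
\end{theoremintro}

\noindent
Our example lies at the boundary between oscillation and non-oscillation. Let $\ell_n$ be the $n$th iterated logarithm, with $\ell_0=x$, and put
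$$\omega_n\ :=\ \frac1{\ell_0^2}+\frac1{(\ell_0\ell_1)^2}+\cdots+\frac1{(\ell_0\cdots\ell_n)^2}.$$
It is classical that the nonzero solutions of $4y''+fy=0$ do not oscillate for $f=\omega_n$, and do oscillate for $f=\omega_n+c(\ell_0\cdots\ell_n)^{-2}$ with real $c>0$. The formal limit of the $\omega_n$ satisfies
\begin{equation}\label{eq:fe}\tag{$\ast$}
x^2f\ =\ 1+f\circ\log.
\end{equation}
We call a real analytic germ $f$ at $+\infty$ satisfying \eqref{eq:fe} an {\em $\omega$-germ}. For such $f$ the operator $\tau\colon y\mapsto x^{1/2}\cdot(y\circ\log)$ acts with determinant~$1$ on the space of solutions of $4y''+fy=0$. We say that $f$ is {\em resonant\/} if the nonzero solutions oscillate and the powers of $\tau$ are unbounded. The $\omega$-germs are parametrized by periodic analytic functions, and a nonempty open set of these yields resonant germs. Theorem~\ref{thm1} comes from an exact criterion:

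\begin{theoremintro}\label{thm2}
Let $f$ be an $\omega$-germ. Then $(\R_{\an,\exp},f)$ is o-minimal. It has an o-minimal expansion that is not exponentially bounded if and only if $f$ is not resonant.
\end{theoremintro}

\noindent
The obstruction itself involves only composition. Recall that $\T$ and $\No$ have the first-order property of being $\omega$-free.

\begin{theoremintro}\label{thm3}
Let $H$ be a Hardy field that is closed under composition and contains $\log x$ and a resonant $\omega$-germ. Then $H$ is not $\omega$-free, and every positive infinite element of $H$ is $\ge\ell_n$ for some $n$.
\end{theoremintro}

\noindent
Such fields exist by Theorem~\ref{thm2}. Thus the extension theorems of \cite{Omega,Max} and of~\cite{Gaps} become false for Hardy fields closed under composition. We do not settle whether {\em some\/} maximal Hardy field is closed under composition; see \cite[Section~8]{AD} for the related question about inversion. Theorem~\ref{thm3} shows that no such field can contain a resonant $\omega$-germ.

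Pairs of o-minimal structures without a common o-minimal expansion are known from~\cite{RSW}, and \cite[Corollary~8.4]{CKP} gives such pairs using Abel functions. In those results one specified structure excludes another. In Theorem~\ref{thm1} one structure excludes all transexponential germs at once.

The plan of our o-minimality proof is that of~\cite{CKP}: apply Lion's criterion~\cite{Lion}, work in an ultrapower, and recover iterated logarithms from derivatives and divided differences. Their theorem covers the $\omega$-germs that are not resonant, but by Theorem~\ref{thm3} it cannot cover the others. We conclude with a count of valuations, an idea that goes back to Wilkie~\cite{W1}. The division into resonant and nonresonant germs reflects the classification of Hill equations under changes of variable~\cite{LP}.

\section{Preliminaries}\label{sec:pre}

\noindent
This section collects the facts about Hardy fields, linear differential equations, and o-minimality on which the later sections rely.

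\subsection*{Notations and terminology}
The letters $i$, $j$, $k$, $m$, $n$ denote elements of $\N=\{0,1,2,\dots\}$, and $\im=\sqrt{-1}$. Germs are at $+\infty$, $x$ is the germ of the identity, and inequalities between germs are meant to hold eventually. For germs, and for elements of an ordered field extending $\R$, we write $a\preceq b$ or $a=O(b)$ if $|a|\le c|b|$ for some real $c$, and we use $\prec$, $\asymp$, $\sim$ in the usual way.

A {\em change of variable\/} is a $C^3$-germ $g$ with $g'>0$ and $g\to+\infty$. We let $g^{\inv}$ be its compositional inverse, and
$$\Sch(g)\ :=\ (g''/g')'-\tfrac12(g''/g')^2$$
its Schwarzian derivative. For a continuous germ $f$ we set
$$g^*f\ :=\ 2\Sch(g)+(g')^2\cdot(f\circ g).$$
The chain rule for $\Sch$ gives $(g\circ h)^*f=h^*(g^*f)$. Since $2\Sch(\log x)=x^{-2}$, equation~\eqref{eq:fe} says that $\log^*f=f$.

Definability is with real parameters. An o-minimal expansion of the real field is {\em exponentially bounded\/} if each definable germ is bounded by an iterate of $\exp$. For an analytic germ $f$, the structure $(\R_{\an,\exp},f)$ is the expansion of $\R_{\an,\exp}$ by the restriction to $[a_0,\infty)$ of a representative of $f$ that is analytic on a neighborhood of this halfline. Its definable sets do not depend on these choices.

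\subsection*{Hardy fields}
For the basic facts below, see~\cite{Ro}. Let $H$ be a Hardy field and $H^{>\R}$ the set of its positive infinite elements. We say that $H$ is {\em closed under composition\/} if $h\circ g\in H$ for all $h\in H$ and $g\in H^{>\R}$. The Hardy field of definable germs of an o-minimal expansion of the real field has this property, and also contains $g^{\inv}$ for each of its positive infinite elements $g$.

Every element of $H$ has a limit in $\R\cup\{\pm\infty\}$, and the derivative of a bounded element tends to $0$. Each $g\in H^{>\R}$ is a change of variable, and $H\circ g^{\inv}$ is then a Hardy field. There is a smallest real closed Hardy field $\Li(H)\supseteq H\cup\R$ that is closed under exponentiation and under taking antiderivatives. A continuous germ that is algebraic over a real closed Hardy field belongs to that field.

\begin{lemma}\label{lem:li}
If $H\circ\log\subseteq H$, then $\Li(H)\circ\log\subseteq\Li(H)$.
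\end{lemma}
\begin{proof}
Let $E$ be the set of $h\in\Li(H)$ with $h\circ\log\in\Li(H)$. This is a subfield of $\Li(H)$ containing $H\cup\R$. It is closed under exponentiation and algebraically closed in $\Li(H)$. The identity $(h\circ\log)'=(h'\circ\log)/x$ shows that $E$ is closed under derivatives and antiderivatives. Hence $E=\Li(H)$.
\end{proof}

\noindent
In our notation, $H$ is {\em $\omega$-free\/} \cite[Section~11.7]{ADH} if for every $f\in H$ there is $b\in H^{>\R}$ such that
$$f-2\Sch(\log b)\ \succeq\ (b'/b)^2.$$
Here $\Sch(\log b)$ is a rational function of $b$ and its derivatives, so this is a first-order condition. It holds in $\T$ and in $\No$; see~\cite{No}.

\subsection*{Equations of order two}
Let $f$ be a continuous germ and $\Sol(f)$ the two-dimensional space of germs of real solutions of $4y''+fy=0$. We say that $f$ {\em generates oscillation\/} if the nonzero solutions have arbitrarily large zeros. Let $N_f(t)$ be the number of zeros in $[a,t]$ of a nonzero solution defined on $[a,\infty)$. By Sturm's separation theorem, the germ $N_f$ is well defined up to $O(1)$. We need the following classical facts; see \cite[Chapter~XI]{Ha}, and \cite[Chapter~6]{Ol} for (L5).
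\begin{enumerate}
\item[(L1)] If $f\le f_1$, then $N_f\le N_{f_1}+O(1)$.
\item[(L2)] If $g$ is a change of variable, then $w\mapsto(g')^{-1/2}\cdot(w\circ g)$ is an isomorphism $\Sol(f)\to\Sol(g^*f)$ preserving Wronskians. So $N_{g^*f}=N_f\circ g+O(1)$, and $2\Sch(g)=g^*0$ does not generate oscillation.
\item[(L3)] Suppose $f$ generates oscillation and $y_1,y_2\in\Sol(f)$ have Wronskian~$1$. Write $y_1+\im y_2=\rho\,\ex^{\im\phi}$ with continuous $\rho>0$ and $\phi$. Then $\phi$ is a change of variable, $\phi'=\rho^{-2}$, $f=\phi^*4$, and $N_f=\phi/\pi+O(1)$.
\item[(L4)] If $\eta$ is continuous and $\int^\infty|\eta|<\infty$, then $N_{4+\eta}=x/\pi+O(1)$. (The Pr\"ufer angle $\alpha$ satisfies $\alpha'=1+\frac14\eta\sin^2\alpha$.)
\item[(L5)] If $Q>0$ is of class $C^2$ and $\int^\infty\big|Q^{-1/4}(Q^{-1/4})''\big|<\infty$, then $4w''+Qw=0$ has a complex solution $w\sim Q^{-1/4}\exp\big(\frac{\im}{2}\int Q^{1/2}\big)$.
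\end{enumerate}
By (L1) and (L2), if $f\in H$ generates oscillation, then
\begin{equation}\label{eq:above}
f\ >\ 2\Sch(g)\qquad\text{for all }g\in H^{>\R}.
\end{equation}

\subsection*{Results on o-minimality}
A {\em regular zero\/} of a $C^1$-map $\R^n\to\R^n$ is a zero at which its Jacobian determinant does not vanish. An {\em Abel function\/} is an analytic $A\colon(0,\infty)\to\R$ such that $A'>0$ and $A(\ex^t)=A(t)+1$ for all $t>0$. Such functions exist by Kneser~\cite{Kn}. We use three theorems. The first is due to Lion~\cite{Lion} and builds on Wilkie's theorem of the complement~\cite{W2}. The second is the valuation inequality; see \cite{DMM,vdD}. The third is \cite[Theorem~1.1, Corollary~1.2]{CKP}.
\begin{enumerate}
\item[(O1)] For each $n$, let $\fF_n$ be an $\R$-algebra of $C^\infty$-functions $\R^n\to\R$ containing the polynomials. Suppose the family $(\fF_n)$ is closed under partial derivatives, reciprocals of functions without zeros, and composition on the right with affine maps. If every map in $(\fF_n)^n$ has only finitely many regular zeros, for each $n$, then the expansion of the real field by all these functions is o-minimal.
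\item[(O2)] In an elementary extension of $\R_{\an}$, nonzero elements whose natural valuations are $\Q$-linearly independent are independent over $\R$ with respect to definable closure.
\item[(O3)] For each Abel function $A$ the structure $(\R_{\an},A|_{[1,\infty)})$ is o-minimal, defines $\exp$, and is not exponentially bounded.
\end{enumerate}

\section{Germs at the Boundary of Oscillation}\label{sec:germs}

\noindent
We first describe all $\omega$-germs and their derivatives, and then deal with those that are not resonant.

\subsection*{Periodic coefficients}
Fix an Abel function $A$. Every analytic germ $f$ equals $A^*Q$ for a unique analytic germ $Q$. From $A\circ\log=A-1$ we get
$$\log^*f\ =\ (A-1)^*Q\ =\ A^*\big(Q\circ(x-1)\big).$$
Thus the $\omega$-germs are exactly the germs $A^*Q$ where $Q\colon\R\to\R$ is analytic with period~$1$. By (L2), the operator $\tau$ from the introduction is an automorphism of $\Sol(f)$ of determinant~$1$. It corresponds to the operator $w\mapsto w\circ(x-1)$ on the solutions of the Hill equation $4w''+Qw=0$.

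\begin{example}
Let
$$Q(t)\ :=\ 4\big(\pi^2+2\pi\sin2\pi t-\cos^4\pi t\big),\qquad w(t)\ :=\ \cos(\pi t)\exp\Big(\frac t2+\frac{\sin2\pi t}{4\pi}\Big).$$
The expression inside the exponential has derivative $\cos^2\pi t$, and differentiating twice gives $4w''+Qw=0$. Moreover, $w(t+1)=-\ex^{1/2}w(t)$. Hence the $\omega$-germ $A^*Q$ is resonant, and $\tau$ has trace $<-2$. This inequality persists under uniformly small periodic perturbations of $Q$. It implies resonance, because it gives an eigenvalue $<-1$, whose eigenvectors change sign infinitely often.
\end{example}

\noindent
{\em In the rest of the paper $f$ is an $\omega$-germ, except where stated otherwise.}

\begin{lemma}\label{lem:zeros}
Suppose $f$ generates oscillation, and $h$ is a change of variable with $h\le\ell_n$ for all $n$. Then $N_f-N_{h^*f}\to+\infty$.
\end{lemma}
\begin{proof}
Write $f=A^*Q$ as above, and let $t_0<t_1$ be zeros of a nonzero solution of $4w''+Qw=0$. Its translates by integers are solutions too. So by Sturm's separation theorem, every solution has a zero in $[t_0+p,t_1+p]$ for each $p\in\Z$. This gives real $c,C>0$ such that $N_Q(t)-N_Q(s)\ge c(t-s)-C$ for all large $s\le t$. By (L2),
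$$N_f-N_{h^*f}\ =\ N_Q\circ A-N_Q\circ A\circ h+O(1).$$
It remains to note that $A-A\circ h\ge A-A\circ\ell_n=n$ for every $n$.
\end{proof}

\subsection*{The derivatives of an $\omega$-germ}
Put $c_j:=(-1)^j(j+1)!$. Differentiating the identity $f=x^{-2}+x^{-2}(f\circ\log)$ gives real constants $a_{ij}$ such that
\begin{equation}\label{eq:down}
f^{(j)}\ =\ x^{-j-2}\Big(c_j+\sum_{i\le j}a_{ij}\,f^{(i)}\circ\log\Big).
\end{equation}

\begin{lemma}\label{lem:asym}
We have $f^{(j)}\sim c_jx^{-j-2}$ for all $j$.
\end{lemma}
\begin{proof}
Set $M:=|f|+\cdots+|f^{(j)}|$. By \eqref{eq:down} there is a real $b>1$ such that $M$ is continuous on $[\log b,\infty)$ and $M(t)\le1+\frac12M(\log t)$ for $t\ge b$. Any bound $\ge2$ for $M$ on $[\log b,b]$ therefore propagates to $[\log b,\infty)$. Now \eqref{eq:down} gives $f^{(i)}\to0$ for all $i\le j$, and a second use of \eqref{eq:down} gives the lemma.
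\end{proof}

\noindent
We also need to express the $f^{(j)}\circ\log$ in terms of the $f^{(j)}$. Let $b_{ij}$ be the integers such that for all smooth germs $F$,
\begin{equation}\label{eq:b}
\Big(x\frac{d}{dx}\Big)^j(x^2F)\ =\ \sum_{i\le j}b_{ij}\,x^{i+2}F^{(i)}.
\end{equation}
Set $P_0:=X^2Y_0-1$, and $P_j:=\sum_{i\le j}b_{ij}X^{i+2}Y_i$ for $j\ge1$. Then \eqref{eq:fe} yields
\begin{equation}\label{eq:up}
f^{(j)}\circ\log\ =\ P_j\big(x,f,\dots,f^{(j)}\big).
\end{equation}
For $F=x^{-3}$ we have $F^{(i)}=\frac12(i+2)c_ix^{-i-3}$. Substituting this in \eqref{eq:b} gives
\begin{equation}\label{eq:simple}
\sum_{i\le j}(i+2)\,b_{ij}\,c_i\ =\ 2(-1)^j.
\end{equation}

\subsection*{The nonresonant case}
Here a suitable Abel function makes the periodic coefficient constant.

\begin{prop}\label{prop:good}
Suppose $f$ is not resonant. Then $f=2\Sch(B)+c\,(B')^2$ for some Abel function $B$ and $c\in\R$. Hence $(\R_{\an,\exp},f)$ has an o-minimal expansion that is not exponentially bounded.
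\end{prop}
\begin{proof}
We first find solutions $y_1,y_2$ of $4y''+fy=0$, possibly complex, such that
$$\xi:=y_1y_2>0,\qquad (\tau y_1)(\tau y_2)=y_1y_2.$$
If the powers of $\tau$ are bounded, then $\tau$ is a rotation with respect to some basis $z_1,z_2$ of $\Sol(f)$, and we take $y_1=z_1+\im z_2$ and $y_2=z_1-\im z_2$. Otherwise $f$ does not generate oscillation, and $\tau$ has real eigenvalues $\mu$ and $\mu^{-1}$, possibly equal. Then we take corresponding real eigenvectors $y_1$ and $y_2$, with signs chosen so that both are eventually positive.

The germ $\xi$ is analytic, and $x\cdot(\xi\circ\log)=\xi$. So an antiderivative $B$ of $1/\xi$ satisfies $(B\circ\log)'=B'$, and $B-B\circ\log$ is a positive constant. After multiplying $y_1$ by a positive constant we have $B-B\circ\log=1$. The equation $B(t)=B(\ex^t)-1$ then extends $B$ to an Abel function. From $4y_i''+fy_i=0$ we obtain
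$$2\xi\xi''-(\xi')^2+f\xi^2\ =\ -(y_1y_2'-y_1'y_2)^2,$$
which is a real constant $c$. Since $2\Sch(B)=\big((\xi')^2-2\xi\xi''\big)/\xi^2$, this gives $f=2\Sch(B)+c\,(B')^2$. The last claim follows from (O3).
\end{proof}

\section{Proving O-minimality}\label{sec:omin}

\noindent
In this section $f$ is an arbitrary $\omega$-germ. A regular zero ``at infinity'' would give a field whose dimension is bounded by the number of values of $\log,f,f',\dots$ needed to describe that zero. We show that the value group of this field is too large.

\subsection*{Differentials in an ultrapower}
Let $\U$ be the ultrapower of $\R$ by a nonprincipal ultrafilter on $\N$. Every real function extends to $\U$, and so $\U$ is an elementary extension of $\R_{\an}$. Let $v\colon\U^\times\to\Gamma$ be the natural valuation and $\U^{>\R}$ the set of positive infinite elements. Every germ defines a function on $\U^{>\R}$. Until the last subsection of this section, ``definable'' refers to $\R_{\an}$.

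Fix a basis of $\U$ over $\R$ with respect to definable closure. Let $\Omega$ be the vector space over $\U$ with basis consisting of the symbols $de$, one for each basis element~$e$. Any $a\in\U$ has the form $F(e_1,\dots,e_n)$, with $F$ definable and $e_1,\dots,e_n$ distinct basis elements. The tuple $(e_1,\dots,e_n)$ lies in no definable set with empty interior. So $F$ is of class $C^1$ near this tuple, and any two such $F$ agree near it. We may therefore set
$$da\ :=\ \sum_i\partial_iF(e_1,\dots,e_n)\,de_i.$$
The map $d\colon\U\to\Omega$ is a derivation that vanishes on $\R$ and obeys the chain rule for definable $C^1$-functions. For a subspace $\Theta$ of $\Omega$ we put
$$W(\Theta)\ :=\ \{a\in\U:\ da\in\Theta\}.$$
This is a subfield of $\U$ that contains $\R$ and is algebraically closed in $\U$. In particular it is real closed, and its value group is a $\Q$-linear subspace of $\Gamma$.

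\begin{lemma}\label{lem:val}
We have $\dim_\Q v\big(W(\Theta)^\times\big)\le\dim_\U\Theta$.
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_m\in\U^\times$ have $\Q$-linearly independent valuations. It is enough to show that $da_1,\dots,da_m$ are linearly independent. Write $(a_1,\dots,a_m)=F(e)$ for a definable map $F$ and a tuple $e$ of distinct basis elements. The Jacobian matrix of $F$ has constant rank on a definable open set whose extension contains $e$. If this rank were $<m$, then $(a_1,\dots,a_m)$ would lie in a definable set of dimension $<m$, contradicting (O2).
\end{proof}

\noindent
For a smooth germ $g$ and $a\in\U^{>\R}$ we set
$$\theta(g,a)\ :=\ d\big(g(a)\big)-g'(a)\,da.$$
Thus if $a\in W(\Theta)$ and $\theta(g,a)\in\Theta$, then $g(a)\in W(\Theta)$. The form $\theta(g,a)$ is $\R$-linear in $g$, vanishes for rational $g$, and satisfies
\begin{align*}
\theta(gh,a)\ &=\ g(a)\,\theta(h,a)+h(a)\,\theta(g,a),\\
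\theta(g\circ\log,a)\ &=\ \theta(g,\log a)+g'(\log a)\,\theta(\log,a).
\end{align*}
In view of \eqref{eq:down} this gives
\begin{equation}\label{eq:span}
\theta(f^{(j)},a)\ \in\ \U\,\theta(\log,a)+\sum_{i\le j}\U\,\theta(f^{(i)},\log a).
\end{equation}
The form $\theta(\log,a)=d(\log a)-da/a$ makes sense for all $a>0$ in $\U$. It turns products into sums, and it vanishes for $a\asymp1$, since $\log$ is definable on compact subintervals of $(0,\infty)$. So there is a $\Q$-linear map $\vartheta\colon\Gamma\to\Omega$ such that $\theta(\log,a)=\vartheta(va)$ for all $a>0$.

\subsection*{Recovering iterated logarithms}
The next lemma says that $m+1$ derivatives of $f$ reveal the sizes of $m+1$ further logarithms.

\begin{lemma}\label{lem:logs}
Let $W\supseteq\R$ be a real closed subfield of $\U$, let $u\in\U^{>\R}$, and put $u_n:=\ell_n(u)$. Suppose $u_0,\dots,u_k\in W$, and for each $j\le m$ the field $W$ contains an element of the form $f^{(j)}(u)\big(1+O(1/u)\big)$. Then $vu_n\in v(W^\times)$ for all $n\le k+m+1$.
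\end{lemma}
\begin{proof}
For $n,r\in\N$, let $\Pi(n,r)$ be the statement that $W$ contains elements
$$w_j\ =\ f^{(j)}(u_n)\big(1+O(1/u_n)\big)\qquad(j=0,\dots,r).$$
We are given $\Pi(0,m)$. By Lemma~\ref{lem:asym} such $w_j$ satisfy $w_j\sim c_ju_n^{-j-2}$. In particular, $\Pi(n,r)$ implies $vu_n\in v(W^\times)$.

\medskip\noindent
{\em Claim 1}. If $\Pi(n,r)$ holds and some $z\in W$ satisfies $z/u_n-1\preceq u_{n+1}^{-r-3}$, then $\Pi(n+1,r)$ holds.

\medskip\noindent
Indeed, for $i\le r$ the element $z^{i+2}w_i$ differs from $u_n^{i+2}f^{(i)}(u_n)\asymp1$ by $O(u_{n+1}^{-r-3})$, since $1/u_n$ is smaller than every power of $1/u_{n+1}$. So by \eqref{eq:up} we have for $j\le r$,
$$P_j(z,w_0,\dots,w_j)\ =\ f^{(j)}(u_{n+1})+O\big(u_{n+1}^{-r-3}\big).$$
The left side lies in $W$, and $f^{(j)}(u_{n+1})\asymp u_{n+1}^{-j-2}$. This proves Claim~1.

\medskip\noindent
{\em Claim 2}. If $r\ge1$ and $\Pi(n,r)$ holds, then $\Pi(n+1,r-1)$ holds.

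\medskip\noindent
The polynomial $R(T):=P_r(u_nT,w_0,\dots,w_r)$ has coefficients $\preceq1$. By \eqref{eq:up} and \eqref{eq:simple},
$$R(1)\ =\ f^{(r)}(u_{n+1})+O(1/u_n)\ \preceq\ u_{n+1}^{-r-2},\qquad R'(1)\ \sim\ 2(-1)^r.$$
As $\U$ is henselian, $R$ has a zero $t\in\U$ with $t-1\preceq u_{n+1}^{-r-2}$. Then $z:=u_nt$ is a zero of the nonzero polynomial $P_r(X,w_0,\dots,w_r)\in W[X]$, so $z\in W$. Now apply Claim~1 with $r-1$ in place of $r$.

\medskip\noindent
Using Claim~1 with $z=u_n$ for $n=0,\dots,k$ we get $\Pi(k+1,m)$. Claim~2 then gives $\Pi(k+1+i,m-i)$ for $i=0,\dots,m$, and the lemma follows.
\end{proof}

\subsection*{Counting valuations}
For a finite set $S\subseteq\U^{>\R}$ and $N\in\N$, let $\Theta(S,N)$ be the subspace of $\Omega$ spanned by the forms $\theta(\log,a)$ and $\theta(f^{(j)},a)$ with $a\in S$ and $j\le N$.

\begin{prop}\label{prop:count}
If $S\subseteq W\big(\Theta(S,N)\big)$, then $W\big(\Theta(S,N)\big)=\R$.
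\end{prop}
\begin{proof}
Suppose not. Then this field has a positive infinite element. Adding it to $S$ preserves the hypothesis, so we may assume $S\ne\emptyset$.

Call $a,b\in\U^{>\R}$ {\em equivalent\/} if $\ell_m(a)-\ell_n(b)\preceq1$ for some $m,n$. This is an equivalence relation, because $a-b\preceq1$ implies $\log a-\log b\preceq1$. Let $S_1,\dots,S_r$ be the equivalence classes in $S$, so $r\ge1$. Choose $n(a)\in\N$ for each $a\in S$ such that any two elements of
$$B_i\ :=\ \big\{\ell_{n(a)}(a):\ a\in S_i\big\}$$
differ by $O(1)$, for $i=1,\dots,r$. Pick $u_i\in B_i$, and define $m_i$ by $m_i+1=(N+1)|B_i|$.

Put $\delta_{i,n}:=v\big(\ell_n(u_i)\big)$. If $a,b\in\U^{>\R}$ and $va$, $vb$ lie in the same archimedean class of $\Gamma$, then $\log a\asymp\log b$, so $\ell_2(a)-\ell_2(b)\preceq1$. It follows that the $\delta_{i,n}$ lie in pairwise distinct archimedean classes, and are thus $\Q$-linearly independent. Let $\Delta$ be their span, and $\Delta_k$ the span of those with $n<k$. Let $V_0$ be the $\Q$-linear span of the finitely many $v\big(\ell_n(a)\big)$ with $a\in S$ and $n\le n(a)$. Take $k$ such that $V_0\cap\Delta\subseteq\Delta_k$, and set $V:=V_0+\Delta_k$. Then $V\cap\Delta=\Delta_k$, so the $\delta_{i,n}$ with $n\ge k$ are linearly independent modulo $V$.

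Let $\Theta$ be the subspace of $\Omega$ spanned by $\vartheta(V)$ and the forms $\theta(f^{(j)},b)$ with $b\in B_1\cup\dots\cup B_r$ and $j\le N$. Then
\begin{equation}\label{eq:upper}
\dim_\U\Theta\ \le\ \dim_\Q V+\sum_{i=1}^r(m_i+1).
\end{equation}
Repeated use of \eqref{eq:span} gives $\Theta(S,N)\subseteq\Theta$, so $W:=W(\Theta)$ contains $S$. If $a\in W\cap\U^{>\R}$ and $va\in V$, then $\log a\in W$. By induction, $W$ therefore contains $\ell_n(a)$ for $a\in S$ and $n\le n(a)$, and also $\ell_n(u_i)$ for $n\le k$. In particular, $V\subseteq v(W^\times)$. Moreover, $W$ contains $b$ and $f^{(j)}(b)$ for all $b\in B_i$ and $j\le N$.

Fix $i$, and let $b_0,\dots,b_{m_i}$ list the elements of $B_i$, each repeated $N+1$ times. For $j\le m_i$, the divided difference $f[b_0,\dots,b_j]$ is a rational expression in the elements $b$ and $f^{(n)}(b)$ with $b\in B_i$ and $n\le N$. So it lies in $W$. The mean value theorem for divided differences holds in $\U$, and gives $\zeta_j$ with $\zeta_j-u_i\preceq1$ and
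$$j!\,f[b_0,\dots,b_j]\ =\ f^{(j)}(\zeta_j)\ =\ f^{(j)}(u_i)\big(1+O(1/u_i)\big).$$
The last equality uses Lemma~\ref{lem:asym} for $f^{(j)}$ and $f^{(j+1)}$. By Lemma~\ref{lem:logs}, the $m_i+2$ elements $\delta_{i,k},\dots,\delta_{i,k+m_i+1}$ lie in $v(W^\times)$. Hence
$$\dim_\Q v(W^\times)\ \ge\ \dim_\Q V+\sum_{i=1}^r(m_i+2).$$
Since $r\ge1$, this contradicts \eqref{eq:upper} and Lemma~\ref{lem:val}.
\end{proof}

\subsection*{Finiteness of regular zeros}
We can now prove the first part of Theorem~\ref{thm2}.

\begin{cor}\label{cor:omin}
The structure $(\R_{\an,\exp},f)$ is o-minimal.
\end{cor}
\begin{proof}
Take $a_0>0$ such that $f$ is represented by a function that is analytic on a neighborhood of $[a_0,\infty)$. Let $(\fF_n)$ be the smallest family of functions $\R^n\to\R$ that is closed under composition and under reciprocals of functions without zeros, and that contains:
\begin{enumerate}
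\item all analytic functions $\R^n\to\R$ definable in $\R_{\an}$;
\item the function $t\mapsto\log(1+t^2)$;
\item the functions $t\mapsto f^{(j)}(a_0+t^2)$ for all $j$.
\end{enumerate}
This family has the closure properties required in (O1). The structure it generates defines $\exp$ and $f|_{[a_0,\infty)}$. It also defines all restricted analytic functions, since $t\mapsto2t/(1+t^2)$ maps $\R$ onto $[-1,1]$. So it is enough to show that each $F=(F_1,\dots,F_n)\in(\fF_n)^n$ has only finitely many regular zeros.

For any $G\in\fF_n$ and $z\in\U^n$ there are a finite $S\subseteq\U^{>\R}$ and $N\in\N$ such that, with $\Theta=\Theta(S,N)$,
\begin{equation}\label{eq:terms}
d\big(G(z)\big)-\sum_i\partial_iG(z)\,dz_i\ \in\ \Theta,\qquad da\ \in\ \Theta+\sum_i\U\,dz_i\quad\text{for all }a\in S.
\end{equation}
For a function as in (1) we take $S=\emptyset$. For (2) and (3) we take $S=\emptyset$ if $z\preceq1$, since $\log$ and $f^{(j)}$ are definable in $\R_{\an}$ on the relevant compact intervals. Otherwise we take $S=\{1+z^2\}$, respectively $S=\{a_0+z^2\}$. The general case follows by induction on the construction of $G$, using the chain rule and taking unions of the sets~$S$.

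Suppose $F$ has infinitely many regular zeros. A sequence of distinct ones gives $z\in\U^n\setminus\R^n$ with $F(z)=0$ at which the Jacobian matrix of $F$ is invertible. Take $S$ and $N$ such that \eqref{eq:terms} holds for $G=F_1,\dots,F_n$ simultaneously. The first part of \eqref{eq:terms} then gives $dz_1,\dots,dz_n\in\Theta$, and the second part gives $S\subseteq W(\Theta)$. By Proposition~\ref{prop:count} we have $z_1,\dots,z_n\in W(\Theta)=\R$, a contradiction.
\end{proof}

\section{The Resonant Case}\label{sec:res}

\noindent
{\em In the first two subsections, $f$ is a resonant $\omega$-germ, and $H$ is a Hardy field such that $f\in H$, $H=\Li(H)$, and $H\circ\log\subseteq H$.} We first show that $f$ stays at the boundary of oscillation relative to every change of variable in $H$.

\subsection*{Amplitudes}
If $f$ were well above this boundary, then its solutions would have a common amplitude in $H$. This is incompatible with resonance.

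\begin{lemma}\label{lem:amp}
For all $g\in H^{>\R}$ we have $0<f-2\Sch(g)\prec(g')^2$.
\end{lemma}
\begin{proof}
The first inequality is \eqref{eq:above}. Write $f=g^*Q$, so
$$Q\ =\ \big((f-2\Sch(g))/(g')^2\big)\circ g^{\inv}$$
is a positive element of the real closed Hardy field $H\circ g^{\inv}$. Suppose towards a contradiction that $Q\succeq1$. Then $R:=Q^{-1/4}$ is a bounded element of this Hardy field. So $R'\to0$ and $R''$ has eventually constant sign, which gives $\int^\infty|RR''|<\infty$. By (L5) and (L2), the equation $4y''+fy=0$ has a complex solution $y=|y|\ex^{\im\psi}$, with $\psi$ continuous, such that
$$\psi\to+\infty,\qquad |y|^2\ \sim\ \xi\ :=\ \big(f-2\Sch(g)\big)^{-1/2}\in H.$$
The solutions $y$ and $\overline y$ are linearly independent. As $\tau$ is real with determinant $1$, we have $\tau y=\alpha y+\beta\overline y$ for complex constants $\alpha,\beta$ with $|\alpha|^2-|\beta|^2=1$. Hence
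$$\big|\alpha+\beta\ex^{-2\im\psi}\big|^2\ =\ \frac{|\tau y|^2}{|y|^2}\ \sim\ \frac{x\cdot(\xi\circ\log)}{\xi}.$$
The germ on the right lies in $H$, so it has a limit in $[0,+\infty]$. The germ on the left takes both values $(|\alpha|+|\beta|)^2$ and $(|\alpha|-|\beta|)^2$ at arbitrarily large arguments. Therefore $\beta=0$ and $|\alpha|=1$. But then the powers of $\tau$ are bounded, a contradiction.
\end{proof}

\begin{cor}\label{cor:omega}
No Hardy subfield of $H$ containing $f$ is $\omega$-free.
\end{cor}
\begin{proof}
For $b\in H^{>\R}$, Lemma~\ref{lem:amp} with $g=\log b$ gives $f-2\Sch(\log b)\prec(b'/b)^2$.
\end{proof}

\subsection*{Excluding slow germs}
A very slow change of variable $h$ would move $f$ to a second germ $h^*f$ whose solutions have far fewer zeros. Lemma~\ref{lem:amp} leaves no room for such a germ in $H$.

\begin{prop}\label{prop:slow}
Let $h\in H^{>\R}$ be such that $f\circ h\in H$. Then $h\ge\ell_n$ for some~$n$.
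\end{prop}
\begin{proof}
Suppose not. All $\ell_n$ lie in $H$, so $h<\ell_n$ for all $n$. The germ $f_1:=h^*f$ lies in $H$ and generates oscillation, and by Lemma~\ref{lem:zeros},
\begin{equation}\label{eq:fewer}
N_f-N_{f_1}\ \to\ +\infty.
\end{equation}
Thus $\kappa:=f-f_1>0$ by (L1). Take $G\in H$ with $G'=\kappa^{1/2}$.

If $G\to+\infty$, then $f_1>2\Sch(G)$ by \eqref{eq:above}, so $f-2\Sch(G)>\kappa=(G')^2$, contradicting Lemma~\ref{lem:amp}. Hence $G$ increases to a real limit $c$. Put $g:=-\log(c-G)\in H^{>\R}$. Then
$$\kappa\ =\ (g')^2\,\ex^{-2g}.$$
Write $f=g^*Q$. Lemma~\ref{lem:amp} gives $0<Q<1$. For $w\in\Sol(Q)$, the germ $E:=w^2+4(w')^2$ satisfies
$$E'\ =\ 2ww'(1-Q)\ \le\ E/2,$$
and so $w^2\preceq\ex^{x/2}$. By (L2), every $y\in\Sol(f)$ therefore satisfies $y^2\preceq\ex^{g/2}/g'$.

Take $\rho$ and $\phi$ for $f$ as in (L3). Then $\kappa\rho^2\preceq g'\ex^{-3g/2}$, and thus $\int^\infty\kappa\rho^2<\infty$. We have $f_1=\phi^*(4+\eta)$, where the continuous germ $\eta$ is given by $\eta\circ\phi=-\kappa/(\phi')^2$. Now
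$$\int^\infty|\eta|\ =\ \int^\infty\kappa/\phi'\ =\ \int^\infty\kappa\rho^2\ <\ \infty.$$
So (L2), (L3), and (L4) give $N_{f_1}=\phi/\pi+O(1)=N_f+O(1)$. This contradicts~\eqref{eq:fewer}.
\end{proof}

\subsection*{Proofs of the main theorems}
We now drop the standing assumptions on $f$ and $H$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $f\in H$ be a resonant $\omega$-germ. We have $H\circ\log\subseteq H$, so by Lemma~\ref{lem:li} the results above apply to $\Li(H)$. Corollary~\ref{cor:omega} shows that $H$ is not $\omega$-free. If $h\in H^{>\R}$, then $f\circ h\in H$, so $h\ge\ell_n$ for some $n$ by Proposition~\ref{prop:slow}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
In view of Corollary~\ref{cor:omin} and Proposition~\ref{prop:good}, it remains to consider a resonant $\omega$-germ $f$. Such germs exist by the example in Section~\ref{sec:germs}. Put $\mathcal R:=(\R_{\an,\exp},f)$, and let $H$ be the Hardy field of any o-minimal expansion of $\mathcal R$. Theorem~\ref{thm3} applies to $H$. For $g\in H^{>\R}$ it gives $g^{\inv}\ge\ell_n$ for some $n$, so $g$ is bounded by the $n$th iterate of $\exp$. Thus the expansion is exponentially bounded. Moreover, $H$ is not $\omega$-free, and so is not elementarily equivalent to $\No$.
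\end{proof}

\noindent
The restricted analytic functions play no role in the obstruction:

\begin{cor}
Every o-minimal expansion of the real field that defines a resonant $\omega$-germ is exponentially bounded.
\end{cor}
\begin{proof}
By \cite{Sp}, adding $\exp$ preserves o-minimality. Now argue as in the last proof.
\end{proof}

\begin{cor}\label{cor:max}
There is an exponentially bounded o-minimal expansion of the real field that has no o-minimal expansion with more definable sets. There is also a Hardy field that is maximal among Hardy fields closed under composition, is not $\omega$-free, and has no element $h$ with $n<h<\ell_n$ for all $n$.
\end{cor}
\begin{proof}
Both o-minimality and being a Hardy field closed under composition are preserved under unions of chains. Apply Zorn's lemma, starting from the structure $\mathcal R$ above, respectively from its Hardy field, and use Theorems~\ref{thm1} and~\ref{thm3}.
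\end{proof}

\subsection*{Final remarks}
The Hardy field of $\mathcal R$ embeds into $\No$ by~\cite{No}, and it has an $\omega$-free Hardy field extension by~\cite{Omega}. Lemma~\ref{lem:li} and Corollary~\ref{cor:omega} locate the difficulty precisely: no such extension is closed under the single substitution $h\mapsto h\circ\log$. Any attempt to realize the surreals of countable length as a Hardy field closed under composition must therefore avoid resonant germs from the start. Is the Hardy field of some o-minimal structure isomorphic to that differential field, assuming the continuum hypothesis?

Suppose the $\omega$-germ $f$ does not generate oscillation. Then the logarithmic derivatives of its nonzero solutions satisfy a Riccati equation, so the germ of the Abel function $B$ in Proposition~\ref{prop:good} is definable in the Pfaffian closure of $(\R_{\an,\exp},f)$. We expect, but have not proved, that $(\R_{\an,\exp},f)$ itself is exponentially bounded in this case as well. If so, taking the Pfaffian closure does not preserve exponential boundedness; compare~\cite{MS}.

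\end{document}
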